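\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\n}{\mathfrak n}
\newcommand{\m}{\mathfrak m}
\newcommand{\vf}{\mathfrak v}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\dd}{\mathsf d}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\depth}{depth}

\title{Projective and Conformal Invariants of Arbitrary Weight\\
and the Classification of Natural Quantizations}
\author{Claude}
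\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

Keywords: Conformal Invariants, Projective Structures, Differential Operators, Quantizations

\medskip

MSC [2020]: 53C18, 53A55, 53B10, 58J70, 17B56

\begin{abstract}
We study the local invariants and natural operators of projective and conformal structures, with no bound on their order. In even dimension, where the ambient metric is obstructed, we prove that every orientation-independent scalar conformal invariant is a limit, with respect to the dimension, of Weyl invariants of Fefferman and Graham. In all dimensions, we prove that every invariant tensor of the linearized theory is the leading part of a true invariant, and we count the scalar invariants of each weight. We show that a multilinear invariant operator of the flat model has a curved analogue as soon as two of its arguments are not sources of first BGG operators. As an application, we classify natural equivariant quantizations.
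\end{abstract}

\section{Introduction}

By an \emph{invariant operator} of a projective or conformal structure we mean a multilinear differential operator which is given by a universal polynomial formula and depends only on the structure. When it has no argument, it is an \emph{invariant tensor}, such as the Weyl curvature. A \emph{natural quantization} is a bilinear example: it takes a symbol $P$ and a section $s$ to $Q(P)s$, where $Q(P)$ has principal symbol $P$.

Over the flat models, equivariant quantizations exist and are unique for generic weights (\cite{LO,DLO}). Existence over curved projective manifolds is due to M.~Bordemann for densities (\cite{Bo}) and to S.~Hansoul for tensor bundles (\cite{Ha}). The introduction of \cite{Ha} closes with two problems. One of them, existence in conformal geometry, was solved in \cite{MR,CS}. The other is to classify the natural quantizations. F.~Radoux showed in \cite{Ra} that curvature terms destroy uniqueness, and left their complete description open. To describe them, one has to know how the curvature can enter an invariant formula. This is the main problem of parabolic invariant theory, and it is the problem we address.

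Let us recall what is known for scalar conformal invariants. Complete contractions of the derivatives of the curvature of the ambient metric of C.~Fefferman and C.R.~Graham are invariants, called \emph{Weyl invariants}. By the work of T.~Bailey, M.~Eastwood and C.R.~Graham (\cite{BEG}, see also \cite{FG}), they give all the \emph{even} (orientation-independent) invariants when the dimension $n$ is odd. When $n$ is even, the ambient metric is obstructed and this description stops at weight $n$. Beyond that weight, A.R.~Gover's tractor constructions give the invariants outside an exceptional range (\cite{Go2}, and \cite{Go1} for projective structures). C.R.~Graham and K.~Hirachi (\cite{GH}) form contractions depending on an auxiliary ambiguity tensor, and state that all even invariants are among the combinations which turn out not to depend on it. Their description does not tell which combinations have this property, nor how many there are.

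For operators, the obstruction has visible effects: the flat operator $\Delta^k$ has no curved analogue when $n$ is even and $2k>n$ (\cite{Gr,GoH}), although most linear operators have one (\cite{ES}). V.~Ovsienko and P.~Redou raised the same question for bilinear operators (\cite{OR}). Pairings for non-excluded weights are constructed in \cite{Kr}. The ambient constructions of \cite{Al,CLY} are limited, in even dimension, to orders below the obstruction.

In this paper we obtain four results, none of which restricts the order.

\begin{itemize}
\item \emph{Construction} (Theorem~\ref{fft}). The Weyl invariants $W_i(t)$ depend rationally on the dimension $t$. For $n$ even, the even scalar conformal invariants in dimension $n$ are exactly the values at $t=n$ of the combinations $\sum c_i(t)W_i(t)$, with rational coefficients, that have no pole there.

\item \emph{Existence} (Theorem~\ref{lift}). Every invariant tensor of the linearized theory is the leading part of an invariant tensor. Every flat multilinear invariant operator has a curved analogue, provided in the even-dimensional conformal case that two of its arguments are not sources of first BGG operators. For bilinear operators on densities, this only excludes the conformal weights $0,1,2,\dots$

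\item \emph{Enumeration} (Theorem~\ref{count}). Let $c(\Delta,d)$ be the number of independent even scalar conformal invariants of weight $\Delta$ whose leading part has degree $d$ in the curvature. In every dimension $n\geq3$,
\begin{equation}\label{molien}
\sum_{\Delta,d}c(\Delta,d)\,q^\Delta u^d=
\int_{O(n)}\frac{\det(1-qa)}{\prod_{k\geq2}\det(1-uq^k a|_{N_k})}\,da,
\qquad N_k=S^k\C^n\otimes S^2_0\C^n-S^{k+1}\C^n\otimes\C^n .
\end{equation}
There is a similar formula for odd scalars, for tensors and for projective structures.

\item \emph{Quantizations} (Theorem~\ref{quant}). Under a regularity assumption on the weights, the natural quantizations which extend a given flat one form an affine space whose parameters we give explicitly.
\end{itemize}

Our method is the following. The linearized curvatures form a module $N$ over the abelian Lie algebra $\n$ of quadratic symmetries of the flat model. The obstructions to completing a linearized invariant are detected by the first homology of $\n$ with values in tensor powers of $N$. We view $N$ as a sheaf on $\n^*$. In the conformal case it can only be singular along the null cone, and the obstruction of the ambient metric comes from this singularity. Now the triples of null vectors with sum zero form a complete intersection. It follows that the cone contributes nothing to the homology of a product of \emph{three} factors. What remains comes from the vertex of the cone. It is carried by one explicit $2$-cocycle, and we show that it obstructs nothing.

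Several ingredients are borrowed. The composition factors in Section~\ref{module} belong to the known theory of generalized Verma modules (\cite{BC}); we prove what we need. Continuation in the dimension is a familiar device since T.~Branson's definition of the $Q$-curvature (\cite{Br}); what is new here is that it yields every even invariant. One step compares Casimir eigenvalues, as in \cite{DLO,Ha}. Integrals like (\ref{molien}) count Lagrangians modulo divergences in field theory (\cite{HLMM}), and Corollary~\ref{homology} is an analogue for $\n$ of the covariant Poincar\'e lemma (see \cite{BBH}). For projective and odd-dimensional conformal structures, many instances of Theorem~\ref{lift} were known (\cite{BEG,ES,Go1,Al,CLY}).

Some questions remain open. Theorem~\ref{fft} does not cover odd invariants, although the other results do. In even dimension, our formula is only a lower bound for non-scalar tensors with a quadratic leading part. Finally, we do not treat CR structures, for which $\n$ is not abelian.

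\section{Basic notions and notations}

We consider projective structures in dimension $n\geq2$, with $G_0=GL(n,\R)$ and $\g=\mathfrak{sl}(n+1)$, and conformal structures in dimension $n\geq3$, with $G_0=O(n)\times\R^+$ and $\g=\mathfrak{so}(n+2)$. Lie algebras and representations are complexified, so the signature plays no role. We call \emph{obstructed case} the conformal case with $n$ even, and \emph{unobstructed cases} the others.

\subsection{The flat model}

The algebra $\g=\g_{-1}\oplus\g_0\oplus\n$ consists of constant, linear and quadratic vector fields on $\R^n$. We set $R=S(\n)$. The letters $V,V_i,W$ denote irreducible tensor representations of $G_0$, twisted by a character, and $T=\C^n$ is the tangent representation.

Let $J(V)$ be the $\g$-module of polynomial fields of type $V$ on $\R^n$. It is graded by the action of the Euler field, and $\n$ raises the degree by one. For a graded $\g$-module $X$, let $X^\vee$ be its graded dual, twisted by the Cartan involution which exchanges $\g_{-1}$ and $\n$. We use the following standard facts (\cite[Ch.~3 and 9]{Hu}). The module $J(V)^\vee$ is a generalized Verma module, and is free over $R$. Hence $J(V)$ has finite length. Each of its simple subquotients is generated over $R$ by its lowest component, is determined by this component, and is isomorphic to its dual. In particular, $J(V)$ is finitely generated over $R$.

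\begin{defi}
The representation $V$ is \emph{ordinary} if $J(V)$ has no nonzero finite-dimensional $\g$-submodule, that is, if $V$ is not the source of a first BGG operator.
\end{defi}

Conformal densities of weight $w$ are ordinary unless $w\in\{0,1,2,\dots\}$. The elements of $J(V)$ killed by a power of $\n$ form a finite-dimensional $\g$-submodule, so that $J(V)^\n=0$ if $V$ is ordinary.

Near the origin, we describe a structure by a field $h$ of a certain type $U$. In the projective case, $h$ is the trace-free part of the Christoffel symbols. In the conformal case, the metric is $1+h$ with $\operatorname{tr}h=0$ and $h(0)=0$, and sections are written in the frame $(1+h)^{-1/2}\partial_i$. With these conventions, $G_0$ and $\n$ act \emph{linearly} on $h$ and on the sections, by their flat actions. The variation of the flat structure along a vector field is a morphism $\gamma$ of $\g$-modules.

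\begin{defi}
The \emph{module of linearized curvatures} $N$ is defined by the exact sequence
\begin{equation}\label{seq}
0\to\g\to J(T)\xrightarrow{\ \gamma\ }J(U)\to N\to0 .
\end{equation}
We denote by $\vf$ and $\cC$ the parts of positive degree of $J(T)$ and $J(U)$. Then $N=\cC/\gamma(\vf)$, and $\pi:\cC\to N$ is the projection.
\end{defi}

The module $N$ has the infinitesimal character of $\g$. The type $U$ is ordinary: a finite-dimensional submodule of $J(U)$ has no negative degree, so it is trivial and lies in degree $0$, where $J(U)$ has no $\g_0$-invariant.

\subsection{Invariant operators}

Fix $V_1,\dots,V_r,W$, with $r\geq0$, and set $J=J(V_1)\otimes\dots\otimes J(V_r)$. An operator given by a universal formula is determined by its value at the origin, whence the following definition.

\begin{defi}
An \emph{invariant operator} is a $W$-valued polynomial $f(h,s)$ in finitely many Taylor coefficients of $h\in\cC$ and $s\in J$, linear in $s$, which is equivariant under the formal diffeomorphisms fixing $0$ with linear part in $G_0$.
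\end{defi}

We write $f=\sum f_d$, with $f_d:S^d\cC\otimes J\to W$. Because of the dilations, $f_d$ vanishes except in the degree of $W$, so only boundedly many $d$ occur. Let $\cI^d$ be the space of invariant operators with $f_0=\dots=f_{d-1}=0$. A \emph{scalar invariant} is one with $r=0$ and $\dim W=1$; its \emph{weight} $\Delta$ is the degree of $W$. In the conformal case $\Delta$ is the number of derivatives of the metric in each term, and the invariant is \emph{even} or \emph{odd} according as $O(n)$ acts on $W$ trivially or by $\det$.

Choose graded $G_0$-stable decompositions $\vf=\n\oplus\vf'$ and $\cC=\gamma(\vf)\oplus K$. Since $[\vf,\vf]\subset\vf'$, the ideal $\vf'$ generates a normal subgroup $D$ of our group of formal diffeomorphisms, and the whole group is $(G_0\ltimes\exp\n)\ltimes D$.

\begin{lem}\label{normal}
The lowest nonzero component $f_d$ of a $D$-invariant polynomial factors through $S^dN\otimes J$. Conversely, every $b\in\Hom_{G_0}(S^dN\otimes J,W)$ is the component of degree $d$ of a $G_0\ltimes D$-equivariant polynomial $\hat b$ with no component of lower degree.
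\end{lem}

\begin{proof}
For $\xi\in\vf'_k$, the diffeomorphism $\exp\xi$ adds to $h$ the term $\gamma(\xi)$ and terms of degree greater than $k$. As $\gamma$ is injective on $\vf'$, induction on $k$ gives a unique $\phi_h\in D$ such that all components of $\phi_h\cdot h$ lie in $K$. Its Taylor coefficients are polynomial in $h$, and $\phi_0=\mathrm{id}$. The $D$-invariant polynomials are therefore the pull-backs of arbitrary polynomials by the $G_0$-equivariant map
\[
\nu(h,s)=\phi_h\cdot(h,s)=\bigl(\nu_0h+O(h^2),\ s+O(h)s\bigr),
\]
where $\nu_0$ is the projection of $\cC$ onto $K\cong N$. Both assertions follow.
\end{proof}

\subsection{The question}

\begin{defi}
The space of \emph{linearized invariants} of degree $d$ is
\[
\cL^d=\Hom_{G_0}\bigl(H_0(\n,S^dN\otimes J),W\bigr).
\]
\end{defi}

By Lemma~\ref{normal}, the \emph{leading part} $f\mapsto f_d$ is an injection
\begin{equation}\label{lead}
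\cI^d/\cI^{d+1}\to\cL^d .
\end{equation}
The space $\cL^0$ consists of the invariant operators of the flat model, and a preimage of such an operator is a \emph{curved analogue}. We want to know when (\ref{lead}) is onto, what the dimension of $\cL^d$ is, and how to produce the invariants.

\section{Tensor products of $\n$-modules}

In this section, modules are graded $R$-modules, bounded below, with finite-dimensional components. Complexes are bounded and taken up to quasi-isomorphism; we call \emph{position} the cohomological degree. Tensor products are over $\C$, with the diagonal action of $\n$.

\subsection{Depth}

\begin{defi}
The \emph{depth} of a complex $X$ is the least $i$ such that $H^i(\n,X)\neq0$.
\end{defi}

Since $H_j(\n,X)\cong H^{n-j}(\n,X)\otimes\Lambda^n\n$, we have $\depth X\geq n-j$ exactly when $H_i(\n,X)=0$ for all $i>j$. A lower bound for the depth is preserved by extensions. Moreover,
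\begin{equation}\label{shift}
\depth(X\otimes X')\geq\depth X+a\quad\text{if $X'$ has cohomology only in positions $\geq a$.}
\end{equation}
Indeed, we may assume that $X'$ is a module. Its filtration by the degree has trivial quotients, and finitely many of them contribute to each degree of $X\otimes X'$.

Let $\m=\n R$. If $X$ has finitely generated cohomology, its depth is also the least $i$ for which the local cohomology $H^i_\m(X)$ is nonzero, and for this $i$ one has $H^i(\n,X)=H^i_\m(X)^\n$. By local duality, $H^i_\m(X)$ is the graded dual of $\Ext^{n-i}_R(X,R)$, up to a shift (see \cite[Ch.~3]{BH}).

\subsection{Products of three factors}

Here we are in the conformal case, so that $\operatorname{Spec}R=\C^n$ contains the null cone $\langle y,y\rangle=0$.

\begin{defi}
A complex is \emph{admissible} if its cohomology is finitely generated and vanishes in negative positions, and if away from the origin it is locally isomorphic to a module (in position $0$) of projective dimension at most one, which is free off the null cone.
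\end{defi}

Every finitely generated $G_0$-equivariant module $X$ is admissible. Indeed, the support of $\Ext^j_R(X,R)$ has codimension at least $j$ and is stable under the complex conformal linear group. This group has three orbits, of codimensions $0$, $1$ and $n$.

\begin{prop}\label{three}
Let $X_1,\dots,X_k$ be admissible, with $\depth X_i\geq a_i\geq0$. Then
\[
\depth(X_1\otimes\dots\otimes X_k)\geq\min(n-1,\textstyle\sum a_i).
\]
If at least three of the integers $a_i$ are positive, the depth is at least $\min(n,\sum a_i)$.
\end{prop}

\begin{proof}
By local duality, $H^j_\m(X_i)$ is finite-dimensional for $j\leq n-2$. Let $T_i=\tau_{\leq n-2}\mathbf R\Gamma_\m(X_i)$, and let $C_i$ be the cone of $T_i\to X_i$. Then $T_i$ has finite-dimensional cohomology, in positions $\geq a_i$. The complex $C_i$ has depth at least $n-1$, and it is admissible because $H^0_\m(X_i)$ injects into $H^0(X_i)$.

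The product of the $X_i$ is an iterated extension of the products in which each $X_i$ is replaced by $T_i$ or $C_i$. The product of all the $T_i$ has depth at least $\sum a_i$. By (\ref{shift}), any other has depth at least $n-1$, and at least $n$ if it contains a $T_i$ with $a_i>0$. Using (\ref{shift}) again, it remains to prove that
\[
\depth(C_1\otimes C_2\otimes C_3)\geq n .
\]

The minimal free resolution $F_i$ of $C_i$ lies in positions $\geq-1$. The ring $R^{\otimes3}$ is free over the diagonal copy of $R$. Thus the homology of $\n$ with values in our product is computed by the restriction $F$ of $F_1\otimes F_2\otimes F_3$ to the linear space
\[
\Pi=\{(y_1,y_2,y_3):y_1+y_2+y_3=0\}.
\]
We have to show that $H^j(F)=0$ for $j<0$.

The three functions $\langle y_i,y_i\rangle$ form a regular sequence on $\Pi$. Indeed, their common zeros are given by $\langle y_1,y_1\rangle=\langle y_1,y_2\rangle=\langle y_2,y_2\rangle=0$. As $n\geq3$, no hyperplane is totally isotropic, so the part where $y_1\neq0$ has dimension $(n-1)+(n-2)=2n-3$. The part where $y_1=0$ has dimension $n-1\leq2n-3$.

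Suppose that $\bigoplus_{j<0}H^j(F)\neq0$, and let $\mathfrak p$ be a minimal prime of its support. Let $c$ be the number of the functions $\langle y_i,y_i\rangle$ which belong to $\mathfrak p$. The local ring of $\Pi$ at $\mathfrak p$ has depth at least $c$. Since $C_i$ is free off the cone, $F_{\mathfrak p}$ is homotopy equivalent to a free complex in positions $\geq-c$. Its cohomology in negative positions has finite length. The acyclicity lemma (\cite[Lemme~1.8]{PS}) states that, over a local ring of depth at least $c$, a finite free complex $0\to L_c\to\dots\to L_0$ whose higher homology has finite length has no higher homology. This is a contradiction.
\end{proof}

\begin{rem}
With two factors, the two quadrics coincide on $y_1+y_2=0$, and the argument fails. This is where the obstructions of \cite{Gr,GoH} can appear.
\end{rem}

\section{The module of linearized curvatures}\label{module}

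\subsection{Young diagrams and composition factors}

\begin{prop}\label{proj}
In the projective case, $N$ is a simple $\g$-module, and $\pi$ has a $G_0$-equivariant $R$-linear section.
\end{prop}

\begin{proof}
We write highest weights so that $\n$ has weight $(1,0,\dots,0)$. Then $\cC_k=S^{k-1}\n\otimes(2,0,\dots,0,-1)$. By Pieri's rule, $\cC$ is multiplicity free and its weights $\mu$ have at most two positive entries. Those with $\mu_2\leq0$ are $(k+1,0,\dots,0,-1)$ for $k\geq1$ and $(k,0,\dots,0)$ for $k\geq2$. These are exactly the weights of $\vf/\n\cong\gamma(\vf)$. The components with $\mu_2\geq1$ thus span a complement of $\gamma(\vf)$. It is stable under $\n$, which adds one box.

By Kostant's theorem (\cite{Ko}), the lowest components compatible with the infinitesimal character of $\g$ are $(0,\dots,0,-1)$, the weights $(2,1^{j-1},0,\dots,0,-1)$ for $1\leq j<n$, and $(2,1^{n-1})$. Just one of them has exactly two positive entries. Hence $N$ has a single composition factor.
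\end{proof}

\begin{nota}
In the conformal case, $[l,p,\dots]$ is the representation of $O(n)$ on trace-free tensors whose Young diagram has rows $l,p,\dots$ For $n=3$ we have $[l,2]=0$, and $[l,0]$, $[l,1]$ both have highest weight $l$.
\end{nota}

\begin{prop}\label{conf}
In the conformal case, $N$ contains $[l,p]$ once in each of the degrees $l+2-p+2j$, for $l\geq2$, $0\leq p\leq2$ and $j\geq0$, and contains nothing else.

If $n$ is odd, $N$ is simple. If $n$ is even, let $N'=RN_2$. Then $N''=N/N'$ is simple, its lowest component is $[2,0]$ in degree $n$, and it contains $[2,2]$ in the degrees $n+2,n+4,\dots$
\end{prop}

\begin{proof}
By (\ref{seq}), $N_k$ vanishes for $k\leq1$ and is given by (\ref{molien}) for $k\geq2$. The first assertion follows from $S^k\C^n=\bigoplus_j[k-2j]$ and from the rules, valid for $l\geq1$ if terms which are not diagrams are omitted,
\begin{align*}
[l]\otimes[1]&=[l+1]+[l,1]+[l-1],\\
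[l]\otimes[2]&=[l+2]+[l+1,1]+[l,2]+[l]+[l-1,1]+[l-2].
\end{align*}

A simple module whose lowest component has degree $k$ and highest weight $\mu$ can have the infinitesimal character of $\g$ only if, up to order and signs,
\begin{equation}\label{char}
(\tfrac n2-k,\ \mu_1+\tfrac n2-1,\ \mu_2+\tfrac n2-2,\dots)=(\tfrac n2+1,\ \tfrac n2,\ \tfrac n2-2,\ \tfrac n2-3,\dots).
\end{equation}
For a composition factor of $N$, this forces $l=2$. If $n=3$, then $k=3$ and $N$ is simple. If $n\geq4$, the possibilities are $[2,2]$ in degree $2$ or $n-2$, and $[2,0]$ in degree $n$. These types occur only in even degrees, so $N$ is simple when $n$ is odd.

Let $n$ be even. As $N_2$ is the lowest component, $N'$ is a $\g$-submodule. For $n\geq6$, consider the simple module with lowest component $[2,2]$ in degree $n-2$. Since (\ref{char}) has no solution with $k=n-1$, this module agrees in degree $n-1$ with the generalized Verma module $R\otimes[2,2]$. So it contains $[2,2,1]$ and cannot occur in $N$. Thus, for all even $n$, the module $N''$ is zero or simple with lowest component $[2,0]$ in degree $n$. It is not zero, because the linear part of the obstruction tensor (\cite[Ch.~3]{FG}) is a nonzero map on $N_n$ which kills $\n N$.

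Finally, by (\ref{char}), a composition factor of the kernel of $R\otimes[2,0]\to N''$ has lowest component $[1]$ in degree $n+1$. As $R\otimes[1]$ does not contain $[2,2]$, all the copies of $[2,2]$ in $R\otimes[2,0]$ survive in $N''$.
\end{proof}

\subsection{Comparison with the adjoint representation}

Let $Z$ be the Koszul resolution of the $R$-module $\g$, shifted so that its cohomology is in position $2$. Thus $Z^{2-j}=R\otimes\Lambda^j\n\otimes\g$. An equivariant chain map from $Z$ to a module $M$ is the same as a $G_0$-invariant $2$-cocycle of $\n$ with values in $\Hom(\g,M)$.

The dual of (\ref{seq}) is an exact sequence $0\to N^\vee\to J(U)^\vee\to J(T)^\vee\to\g\to0$ with free middle terms. It gives an equivariant chain map
\begin{equation}\label{dual}
Z\to N^\vee\quad\text{whose cone has depth at least $n$.}
\end{equation}
The next proposition says that $N$ behaves almost as well, and that the corresponding map lifts to $\cC$. We postpone its proof to Section~\ref{last}.

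\begin{prop}\label{key}
There is an equivariant chain map $z:Z\to\cC$ such that the cone $Y$ of $\pi z:Z\to N$ has depth at least $n$ in the unobstructed cases, and at least $n-2$ in the obstructed case.
\end{prop}

In particular $\depth N\geq2$. In the conformal case, $Z$ and $Y$ are admissible.

\begin{cor}\label{homology}
For $j\geq1$ there are isomorphisms of $G_0$-modules
\[
H_j(\n,S^dN^\vee)\cong H_{j+2d}(\n,S^d\g).
\]
The same holds for $N$, provided in the obstructed case that $d\geq3$, or that $d=2$ and $j\geq2$.
\end{cor}

\begin{proof}
The cone of $Z^{\otimes d}\to N^{\otimes d}$ is an iterated extension of the complexes $Z^{\otimes i}\otimes Y\otimes N^{\otimes(d-1-i)}$. In the unobstructed cases its depth is at least $n$, by (\ref{shift}). In the obstructed case, Proposition~\ref{three} gives depth at least $n$ for $d\geq3$, and at least $n-1$ for $d=2$. So our map is an isomorphism on $H_j$ in the stated range. It commutes with the symmetric group, whose invariants in $Z^{\otimes d}$ have cohomology $S^d\g$ in position $2d$. For $N^\vee$, use (\ref{dual}) and (\ref{shift}).
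\end{proof}

\section{Construction of the invariants}

\subsection{Lift of linearized invariants}

\begin{lem}\label{step}
Assume that, for every $e>d$, the map
\begin{equation}\label{onto}
H_1(\n,S^e\cC\otimes J)\to H_1(\n,S^eN\otimes J)
\end{equation}
is onto in the degree of $W$. Then {\rm(\ref{lead})} is bijective.
\end{lem}

\begin{proof}
Given $b\in\cL^d$, start from the polynomial $f=\hat b$ of Lemma~\ref{normal}. Since $\n$ acts linearly, a $G_0\ltimes D$-equivariant $f$ is an invariant operator exactly when each $f_e$ is $\n$-invariant. Suppose that this holds for the components of degree less than $e$, where $e>d$.

For $X\in\n$, the polynomial $X\cdot f$ is $D$-invariant, because $D$ is normal, and it has no component of degree less than $e$. Thus $X\cdot f_e$ factors through $S^eN\otimes J$. In terms of the boundary $\partial(X\otimes v)=Xv$, this reads
\[
f_e\circ\partial=c\circ\pi\quad\text{for some }c\in\Hom_{G_0}(\n\otimes S^eN\otimes J,W).
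\]
As $\pi$ and (\ref{onto}) are onto, every $1$-cycle with values in $S^eN\otimes J$, in the degree of $W$, is the image of a $1$-cycle with values in $S^e\cC\otimes J$. Hence $c$ vanishes on cycles, and $c=b'\circ\partial$ for a $G_0$-equivariant $b'$. The components of $f-\hat b'$ are then $\n$-invariant up to degree $e$ included. The process ends after finitely many steps.
\end{proof}

\begin{thm}\label{lift}
The leading part $\cI^d/\cI^{d+1}\to\cL^d$ is bijective in each of the following situations:
\begin{itemize}
\item[\rm(a)] the structure is projective, or conformal of odd dimension;
\item[\rm(b)] $d+r_0\geq2$, where $r_0$ is the number of indices $i$ such that $V_i$ is ordinary;
\item[\rm(c)] $r=0$.
\end{itemize}
\end{thm}

\begin{proof}
Symmetric powers are direct summands of tensor powers, and we may replace $\cC$ by $N$ one factor at a time. So (\ref{onto}) is onto as soon as $H_1(\n,\cC\otimes X)\to H_1(\n,N\otimes X)$ is onto for each of the modules
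\[
X=\cC^{\otimes i}\otimes N^{\otimes(e-1-i)}\otimes J .
\]
In the exact sequence
\[
H_1(\n,Z\otimes X)\to H_1(\n,N\otimes X)\to H_1(\n,Y\otimes X),
\]
the first arrow factors through $H_1(\n,\cC\otimes X)$ by Proposition~\ref{key}. It is therefore enough to know that $\depth(Y\otimes X)\geq n$. In situation (a), this follows from (\ref{shift}).

Assume from now on that we are in the obstructed case. In situation (b), $X$ has at least $e-1+r_0\geq2$ factors of positive depth, and $\depth Y\geq n-2>0$. Proposition~\ref{three} gives the required bound.

In situation (c), only $d\leq1$ is left, and $d=0$ is trivial. By Proposition~\ref{conf}, $H_0(\n,N)=N_2\oplus N''_n$. The projections on these two summands are the leading parts of the Weyl tensor and of the obstruction tensor.
\end{proof}

\begin{rem}
Taking $d=0$ in (b), every flat invariant operator with two ordinary arguments has a curved analogue. Some hypothesis is needed, as the operators of \cite{Gr,GoH} show; they have $r_0=0$. The proof also shows that, for any operator, the step of degree $e$ in Lemma~\ref{step} can only fail when $e+r_0\leq2$. Thus no obstruction is more than quadratic in the curvature.
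\end{rem}

\subsection{Number of invariants}

We now take $r=0$. Consider the virtual representation of $G_0$, finite-dimensional in each degree,
\[
\chi_d=S^dN\otimes\sum_{j=0}^n(-1)^j\Lambda^j\n\ -\sum_{2d<j\leq n}(-1)^jH_j(\n,S^d\g).
\]
The second sum is empty if $2d\geq n$, and is otherwise given by Kostant's theorem.

\begin{thm}\label{count}
For invariant tensors of type $W$, the dimension of $\cI^d/\cI^{d+1}$ is the multiplicity of $W$ in $\chi_d$, provided in the obstructed case that $d\geq3$ or that $\dim W=1$. In particular, formula {\rm(\ref{molien})} holds for all $n\geq3$.
\end{thm}

\begin{proof}
By Theorem~\ref{lift}, we have to compute the multiplicity of $W$ in $H_0(\n,S^dN)$. The modules $N$ and $N^\vee$ are isomorphic under $G_0$. By Corollary~\ref{homology}, the Euler characteristic of the Koszul complex gives $H_0(\n,S^dN^\vee)=\chi_d$ for all $d$. It gives $H_0(\n,S^dN)=\chi_d$ as well, except in the obstructed case with $d=1$ or $2$. Since $N$ contains no scalar, it remains to treat a scalar $W$ of weight $\Delta$, with $d=2$ and $n$ even.

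Let $h_j$ and $h_j^\vee$ be the multiplicities of $W$ in $H_j(\n,S^2N)$ and $H_j(\n,S^2N^\vee)$. They agree for $j\geq2$. Moreover $h_1^\vee=0$. Indeed, by Kostant's theorem the homology of a finite-dimensional $\g$-module contains scalars only in $H_0$ and $H_n$, and $n\neq5$. Comparing Euler characteristics, we get
\begin{equation}\label{euler}
h_0-h_0^\vee=h_1\geq0 .
\end{equation}
We must show that $h_0\leq h_0^\vee$. We may assume that $\Delta\geq4$ and, by the action of $-1\in O(n)$, that $\Delta$ is even.

The module $S^2N$ is filtered with quotients $S^2N'$, $N'\otimes N''$ and $S^2N''$. If a module $M$ is generated by $M_0$, then $H_0(\n,M\otimes M')$ is a quotient of $M_0\otimes M'$. Let $\alpha',\alpha''$ be the multiplicities of $[2,2]$ in $N'_{\Delta-2}$ and $N''_{\Delta-2}$, and let $\beta',\beta''$ be those of $[2,0]$ in $N'_{\Delta-n}$ and $N''_{\Delta-n}$.

Let $W$ be even. Then
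\[
h_0\leq\alpha'+\min(\alpha'',\beta')+\beta'',\qquad\alpha'+\alpha''\leq1,\qquad\beta'+\beta''\leq1 .
\]
If $\beta''=1$, then $\Delta\geq2n\geq n+4$, so that $\alpha''=1$ by Proposition~\ref{conf}, and $\alpha'=\beta'=0$. Thus $h_0\leq1$ in all cases. On the other hand, $N^\vee\subset R\otimes[2]$ consists of polynomial maps on $\R^n$. The symmetric form
\[
(v,w)\mapsto\int_{S^{n-1}}\langle v(y),w(-y)\rangle\,dy
\]
is invariant under $O(n)$ and $\n$. It does not vanish on $(v,|y|^{\Delta-4}v)$ if $v\in N^\vee_2$ is real and nonzero. Hence $h_0^\vee\geq1$.

Let $W$ be odd. If $n\geq6$, it does not occur in $S^2N$. If $n=4$, then $[2,0]\otimes\det$ does not occur in $N$, so the same filtration gives $h_0\leq\alpha'$. This is at most $1$, and vanishes unless $\Delta=4$ or $6$. By (\ref{dual}) and (\ref{shift}), $H_4(\n,S^2\g)=\Lambda^4\n\otimes(S^2\g)^\n$ injects into $H_0(\n,S^2N^\vee)$. The Casimir element and the $O(4)$-invariant of $S^2\n$ then give $h_0^\vee\geq1$ for $\Delta=4$ and $6$.

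To deduce (\ref{molien}), note that $S^d\g$ consists of $O(n)$-tensors with at most $2d$ indices. For $j>2d$, the space $\Lambda^j\n\otimes S^d\g$ therefore has no $O(n)$-invariant. Only the first term of $\chi_d$ contributes, and we integrate its character.
\end{proof}

The last paragraph, Corollary~\ref{homology} and (\ref{euler}) also give, in the conformal case,
\begin{equation}\label{H1}
H_1(\n,S^dN)^{O(n)}=0\qquad\text{for all }d\geq2 .
\end{equation}

\begin{rem}
In even dimension there is thus exactly one even invariant of each even weight $\Delta\geq4$, up to a factor and to invariants of degree at least three. The two odd quadratic invariants in dimension four correspond to exceptional invariants of \cite{BG}.
\end{rem}

\subsection{Continuation in the dimension}

Fix an even dimension $n\geq4$ and a weight $\Delta>0$. Let $\cO$ be the local ring of rational functions of $t$ with no pole at $n$. We call \emph{formula} a linear combination, with coefficients in $\C(t)$, of complete contractions of covariant derivatives of the Riemann tensor. It is evaluated in dimension $m$ by setting $t=m$, and two formulas are identified if they agree for all large $m$. A formula is \emph{regular} if it can be written with coefficients in $\cO$. An identity between contractions with coefficients in $\cO$ which holds for all large $m$ holds formally, hence also in dimension $n$. So a regular formula has a well defined value at $t=n$.

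We use the following result of \cite{BEG} and \cite[Ch.~3, 6 and 9]{FG}. The complete contractions of weight $\Delta$ of the derivatives of the ambient curvature are given by formulas $W_1(t),\dots,W_L(t)$. For all large $m$, their values span the even scalar conformal invariants of weight $\Delta$ in dimension $m$.

\begin{thm}\label{fft}
The even scalar conformal invariants of weight $\Delta$ in dimension $n$ are exactly the values at $t=n$ of the regular formulas of the form $\sum_ic_i(t)W_i(t)$, with $c_i\in\C(t)$.
\end{thm}

To prove it, we carry out the constructions of Section~2 over $\cO$. Let $B^j_d(m)$ be the space of $O(m)$-invariant linear forms on the part of degree $\Delta$ of $\Lambda^j\n\otimes S^d\cC$, in dimension $m$. By Weyl's theorem, it is spanned by complete contractions of $j$ vectors and $d$ Taylor coefficients of $h$. Evaluate these on coefficients $u_i^{\otimes k_i}\otimes v_i^{\otimes2}$, with $v_i$ null. They become polynomials in the scalar products of $2d+j$ vectors, the $\langle v_i,v_i\rangle$ being omitted. Let $B^j_d$ be the $\cO$-span of these polynomials, with the scalar products regarded as indeterminates. It is a finite free $\cO$-module. The scalar products of at most $n$ vectors of $\C^n$ can be prescribed arbitrarily. Therefore
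\begin{equation}\label{special}
B^j_d/(t-n)\to B^j_d(n)\quad\text{is onto, and is bijective if }2d+j\leq n .
\end{equation}

Call \emph{universal} a map given in all large dimensions, and in dimension $n$, by one tensorial expression with coefficients in $\cO$. Universal maps act on the modules $B^j_d$ by substitution, compatibly with evaluation. The cohomology differential $\dd:B^j_d\to B^{j+1}_d$ of $\n$ is of this kind.

We claim that the map $\nu$ of Lemma~\ref{normal} can be chosen universal. Take $\vf'=\n^\perp$ and $K=\ker\gamma^*$, for the tensorial scalar products, and let $\varpi$ be the orthogonal projection of $\vf$ onto $\n$. The maps $\gamma$, $\gamma^*$ and $\varpi$ are universal. The universal endomorphisms of $\vf_k=S^{k+1}\C^m\otimes\C^m$ are polynomials in the scalar products of four vectors. As $n\geq4$, they form a finite $\cO$-algebra whose reduction at $t=n$ is $\operatorname{End}_{O(n)}(\vf_k)$. The element $\gamma^*\gamma+\varpi$ is invertible in this reduction, hence invertible. So $\sigma=(\gamma^*\gamma+\varpi)^{-1}\gamma^*$ is universal. The map $\nu$ consists in applying successively the diffeomorphisms $\exp(-\sigma h_k)$, and the normalization of the trace only introduces the denominator $t$. This proves the claim, with $\nu_0=1-\gamma\sigma$.

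We thus have idempotents $\nu^*$ and $\nu_0^*$, and we set
\[
A^j=\nu^*\bigl(\textstyle\bigoplus_dB^j_d\bigr),\qquad C^j_d=\nu_0^*B^j_d .
\]
Both families are stable under $\dd$, since this is true in all large dimensions. The lowest component of an element of $A^j$ lies in some $C^j_d$, and any $c\in C^j_d$ is the lowest component of $\nu^*c$. The complex $C_d$ evaluates onto $C_d(n)$, which is the dual of the $O(n)$-invariant part of degree $\Delta$ of the Koszul complex of $S^dN$.

\begin{lem}\label{family}
For $d\geq2$, we have $H^1(C_d)=0$, and $H^0(C_d)\to H^0(C_d(n))$ is onto.
\end{lem}

\begin{proof}
Suppose first that $2d\leq n-2$. By (\ref{special}), $C_d/(t-n)$ and $C_d(n)$ agree in positions $0$, $1$ and $2$. So $H^1(C_d/(t-n))=0$ by (\ref{H1}). The long exact sequence shows that multiplication by $t-n$ is onto on $H^1(C_d)$, which vanishes by Nakayama's lemma. The same sequence gives the second assertion.

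As $n$ is even, the remaining case is $2d\geq n$. In dimension $m$, let $E$ be the graded dual of $S^dN$. It is a $\g$-module on which $\g_{-1}$ acts by total derivatives. The homology differential of $\g_{-1}\cong\n^*$ is the total divergence, and defines a universal map $\dd^*:C^{j+1}_d\to C^j_d$. By Kostant's formula (\cite[Thm.~5.7]{Ko}), which is an identity in the enveloping algebra, a suitable constant normalization of $\dd^*$ gives
\[
\square:=\dd\dd^*+\dd^*\dd=\Delta(\Delta-m)-\mathrm{Cas}\qquad\text{on }C^j_d(m).
\]
Here $\mathrm{Cas}$ is the Casimir operator of $E$. On a composition factor generated by a component $[l,p]$ of weight $k$, it acts by
\[
k(k-m)+l(l+m-2)+p(p+m-4).
\]
The space $C^1_d(m)$ corresponds to the components $[1]$ of weight $\Delta-1$ of $E$. If a composition factor contains one of them, then $a=\Delta-k\geq1$, and its generating component occurs in $S^{a-1}\C^m\otimes[1]$. So this component is $[l,p]$ with $p\leq1$ and $l+p\leq a$. Moreover $k\geq2d\geq n$. The eigenvalues of $\square$ on $C^1_d(m)$ are thus among the values at $m$ of finitely many affine functions $\epsilon_i(t)$, which satisfy
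\[
\epsilon_i(n)\geq a(a+2k-n)-a(a+n-2)=2a(k-n+1)>0 .
\]
A fixed power of $\prod_i(\square-\epsilon_i(t))$ vanishes for all large $m$, hence on $C^1_d$. Thus $\square$ is invertible on $C^1_d$, and its inverse, a polynomial in $\square$, preserves cocycles. Every cocycle $c\in C^1_d$ is then equal to $\dd\dd^*\square^{-1}c$. Finally, if $b\in C^0_d$ evaluates to a cocycle in dimension $n$, then $b-\dd^*\square^{-1}\dd b$ is a cocycle with the same value.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{fft}]
The conformal variation of a regular formula $\sum c_iW_i$ is a combination of contractions with coefficients in $\cO$. It vanishes in all large dimensions, hence in dimension $n$.

Conversely, let $I$ be an even invariant in dimension $n$, with leading part of degree $d$. As $N$ contains no scalar, $d\geq2$. By Lemma~\ref{family}, the leading part of $I$ is the value of a cocycle $b\in C^0_d$. Set $f=\nu^*b$. If $\dd f\neq0$, its lowest component is a cocycle in $C^1_e$ for some $e>d$. By the lemma it equals $\dd b'$, and we replace $f$ by $f-\nu^*b'$. After finitely many steps, $f\in A^0$ satisfies $\dd f=0$. It is then a conformal invariant in all large dimensions and in dimension $n$, where it has the same leading part as $I$.

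Substitute in $f$ the series $h=t\,g/\operatorname{tr}g-1$, where $g$ is the expansion of a metric in Riemannian normal coordinates. This writes $f$ as a regular formula. For all large $m$, its value lies in the span of the $W_i(m)$. Comparing ranks of matrices with entries in $\C(t)$, we see that $f$ lies in the $\C(t)$-span of the $W_i$. Since $I-f(n)\in\cI^{d+1}$, we conclude by descending induction on $d$.
\end{proof}

\begin{rem}
In particular, every even scalar invariant in dimension $n$ belongs to a family of invariants defined in all large dimensions. To list them, one clears the poles of a basis of the span of the $W_i$, and divides by $t-n$ every combination which remains regular after this division, until there is none left.
\end{rem}

\subsection{Classification of quantizations}

We return to both geometries. The symbols of order $k$ of the operators from $V_1$ to $V_2$ have type $\Sigma_k=S^kT\otimes V_1^*\otimes V_2$. A natural quantization is a sequence of \emph{quantizations of order $k$}, namely of invariant bilinear operators $Q:\Sigma_k\times V_1\to V_2$ such that $Q(P,\cdot)$ has principal symbol $P$. In each term of an invariant operator of this type, the orders in the two arguments and the degree of the factor in $S(\cC)$ add up to $k$. So the condition on the symbol only involves the flat part $Q_0$.

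\begin{defi}
A representation $V$ is \emph{$k$-regular} if no nonzero flat invariant linear operator of order between $1$ and $k$ acts on fields of type $V$. We write $V^\dagger$ for the tensor product of $V^*$ with the $1$-densities.
\end{defi}

A related condition governs the uniqueness of flat quantizations (\cite{Mi}). Regularity means that $R\otimes V\to J(V)$ is onto, hence bijective, in polynomial degrees at most $k$. Twisting $V$ by $\delta$-densities adds $\delta\operatorname{div}X$ to the action of $X\in\n$. The determinants of these maps are therefore nonzero polynomials in $\delta$, and all but finitely many twists are $k$-regular.

\begin{thm}\label{quant}
Assume that one of $\Sigma_k$, $V_1$, $V_2^\dagger$ is $k$-regular. Then the natural quantizations of order $k$ which extend a given flat one form a nonempty affine space. Through leading parts, its space of translations has associated graded space
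\[
\bigoplus_{d\geq1}\ \bigoplus_{j=2d}^k\Hom_{G_0}\bigl((S^dN)_j\otimes\Sigma_k,\ \Sigma_{k-j}\bigr).
\]
In the unobstructed cases, the same holds with no assumption on the weights if this space is replaced by $\bigoplus_{d\geq1}\cL^d$.
\end{thm}

\begin{proof}
The extensions of a flat quantization, if there are any, form an affine space over $\cI^1$. The last assertion is thus contained in Theorem~\ref{lift}.

Taking the formal adjoint of $(-1)^kQ(P,\cdot)$ replaces $(V_1,V_2)$ by $(V_2^\dagger,V_1^\dagger)$ without changing the $\Sigma_j$. So we may assume that $\Sigma_k$ or $V_1$ is $k$-regular. In the degree of $V_2$, one factor of $J=J(\Sigma_k)\otimes J(V_1)$ can then be replaced by a free $R$-module. In this degree, $H_1(\n,S^dN\otimes J)$ vanishes, and $H_0(\n,S^dN\otimes J)$ is isomorphic under $G_0$ to $S^dN\otimes S(T^*)\otimes\Sigma_k\otimes V_1$. Lemma~\ref{step} applies for every $d\geq0$, and gives the result because $S^{k-j}T\otimes V_1^*\otimes V_2=\Sigma_{k-j}$.
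\end{proof}

\begin{rem}
Flat invariant linear operators of positive order act on $\lambda$-densities only if $\lambda<\frac12$. For operators from $\lambda$-densities to $\mu$-densities with $\mu\leq\lambda$, the assumption therefore holds for every $k$. This includes the basic case $\lambda=\mu$. For projective structures and densities, the description of $N$ in Proposition~\ref{proj} shows that the terms with $d=1$ vanish. The first parameter thus cannot appear before order four, in agreement with \cite{Ra}.
\end{rem}

\subsection{Proof of Proposition~\ref{key}}\label{last}

In the projective case, $N$ is simple, hence isomorphic to $N^\vee$. We compose (\ref{dual}) with the section of Proposition~\ref{proj}. From now on the structure is conformal.

\medskip

We first define $z$. The elements of $\n$ are the fields $X_b=2\langle b,x\rangle x-|x|^2b$. The function $\varphi_b=\langle b,x\rangle$ is a constant multiple of $\operatorname{div}X_b$, so $\varphi$ is a $1$-cocycle of $\n$ with values in functions. Its cup product with $d\varphi$ is the $2$-cocycle
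\[
\alpha_{b,c}=\varphi_b\,d\varphi_c-\varphi_c\,d\varphi_b=\langle b,x\rangle c-\langle c,x\rangle b,
\]
with values in $1$-forms. For $\xi\in\g$, let $z(X_b,X_c)(\xi)$ be the trace-free part of the field of endomorphisms $\xi\odot\alpha_{b,c}$, where $v\odot w=v\otimes w+w\otimes v$. This product is conformally invariant, and $\alpha_{b,c}$ vanishes at $0$. Hence $z$ is a $G_0$-invariant $2$-cocycle with values in $\Hom(\g,\cC)$.

\medskip

Next we show that the class of $\pi z$ is not zero. A $G_0$-invariant $1$-cochain $\n\otimes\g\to N$ reduces, by its degree, to a map $\n\otimes\n\to N_2=[2,2]$, and so vanishes. It is thus enough to see that $\pi z\neq0$. Let $b$ be a highest weight vector of $\C^n$, let $c$ be the next weight vector, and write $\alpha=\alpha_{b,c}$. Then $\langle x,\alpha\rangle=\langle b,\alpha\rangle=0$, and
\[
z(X_b,X_c)(X_b)=\bigl(2\langle b,x\rangle x-|x|^2b\bigr)\odot\alpha
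\]
is a highest weight vector of type $[2,1]$ in $\cC_3$. This highest weight occurs once in $\vf_3=S^4\C^n\otimes[1]$, with vector $|x|^2\langle b,x\rangle\alpha$. Since $\alpha$ is a Killing field, the image of this vector under $\gamma$ is, up to sign,
\[
\bigl(2\langle b,x\rangle x+|x|^2b\bigr)\odot\alpha .
\]
The two displayed tensors are not proportional. Hence $\pi z\neq0$.

Once we know that $\depth N\geq2$, we have $\Ext^2_R(\g,N)=\Hom_R(\g,H^2_\m(N))$, so that $\pi z$ induces a nonzero map
\[
\zeta:\g=H^2_\m(Z)\to H^2_\m(N)
\]
commuting with $\n$ and $\g_0$. The endomorphisms of $\g$ commuting with $\n$ and $\g_0$ are scalars, because the irreducible component $\g_{-1}$ generates $\g$ over $R$. Consequently, if $H^2_\m(N)$ is a sum of copies of $\g$, then $\zeta$ is injective, and it is bijective if there is only one copy.

\medskip

Let $n$ be odd. Then $N\cong N^\vee$ by Proposition~\ref{conf}. By (\ref{dual}), $H^2_\m(N)\cong\g$, and $H^i_\m(N)=0$ for the other $i<n$. So $\zeta$ is bijective and $\depth Y\geq n$.

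\medskip

Let $n$ be even. The elements of $\n$ act locally nilpotently on the enveloping algebra of $\g$ by the adjoint action. The localizations of $N$ in the \v Cech complex computing $H^\bullet_\m(N)$ are therefore Ore localizations, and they are $\g$-modules with the infinitesimal character of $\g$. For $i\leq n-2$, the module $H^i_\m(N)$ is finite-dimensional, so it is a sum of copies of $\g$. Each copy contributes to the $\n$-invariants one component $\g^\n=\n$, of type $[1]$ and degree $1$.

The multiplicity of this component in the cochain space $\Lambda^i\n^*\otimes N$ is
\[
\kappa_i=\dim\Hom_{\mathfrak{so}(n)}(\Lambda^i\C^n\otimes\C^n,N_{i+1}).
\]
For $1\leq i\leq n-1$, the product $\Lambda^i\C^n\otimes\C^n$ is the sum of exterior powers and of the hook $[2,1,\dots,1]$ with $\min(i,n-i)$ rows. Proposition~\ref{conf} then gives
\[
\kappa_0=\kappa_1=0,\qquad\kappa_2=1\ \text{ if }n\geq6,\qquad\kappa_i=0\ \text{ for }3\leq i\leq n-3 .
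\]
Recall that $H^i(\n,N)=H^i_\m(N)^\n$ when $i$ is the depth of $N$. From $\kappa_0=\kappa_1=0$ we deduce that $\depth N\geq2$. Thus $\zeta$ is injective and $\depth Y\geq2$, which settles the case $n=4$.

If $n\geq6$, then $\kappa_2=1$ shows that $\zeta$ is bijective. So $\depth Y\geq3$, and $H^i_\m(Y)=H^i_\m(N)$ for $i\geq3$. Suppose that $i=\depth Y$ is at most $n-3$. Then $H^i(\n,Y)$ contains a component of type $[1]$ and degree $1$. Consider the exact sequence
\[
H^i(\n,N)\to H^i(\n,Y)\to H^{i-1}(\n,\g).
\]
The first term has no such component, since $\kappa_i=0$. Neither has the last one, which lies in degrees at most $2-i$. This contradiction shows that $\depth Y\geq n-2$. \qed

\begin{thebibliography}{99}\small

\bibitem{Al} S.~Alexakis, On conformally invariant differential operators, arXiv:math/0608771.

\bibitem{BEG} T.N.~Bailey, M.G.~Eastwood and C.R.~Graham, Invariant theory for conformal and CR geometry, \emph{Ann. of Math.} 139 (1994).

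\bibitem{BG} T.N.~Bailey and A.R.~Gover, Exceptional invariants in the parabolic invariant theory of conformal geometry, \emph{Proc. Amer. Math. Soc.} 123 (1995).

\bibitem{BBH} G.~Barnich, F.~Brandt and M.~Henneaux, Local BRST cohomology in gauge theories, \emph{Phys. Rep.} 338 (2000).

\bibitem{BC} B.D.~Boe and D.H.~Collingwood, A comparison theory for the structure of induced representations, \emph{J. Algebra} 94 (1985).

\bibitem{Bo} M.~Bordemann, Sur l'existence d'une prescription d'ordre naturelle projectivement invariante, arXiv:math/0208171.

\bibitem{Br} T.~Branson, Sharp inequalities, the functional determinant, and the complementary series, \emph{Trans. Amer. Math. Soc.} 347 (1995).

\bibitem{BH} W.~Bruns and J.~Herzog, \emph{Cohen--Macaulay Rings}, Cambridge University Press, 1993.

\bibitem{CS} A.~\v Cap and J.~\v Silhan, Equivariant quantizations for AHS-structures, \emph{Adv. Math.} 224 (2010).

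\bibitem{CLY} J.S.~Case, Y.-J.~Lin and W.~Yuan, Curved versions of the Ovsienko--Redou operators, arXiv:2206.02476.

\bibitem{DLO} C.~Duval, P.~Lecomte and V.~Ovsienko, Conformally equivariant quantization: existence and uniqueness, \emph{Ann. Inst. Fourier} 49 (1999).

\bibitem{ES} M.~Eastwood and J.~Slov\'ak, Semiholonomic Verma modules, \emph{J. Algebra} 197 (1997).

\bibitem{FG} C.~Fefferman and C.R.~Graham, \emph{The Ambient Metric}, Ann. of Math. Studies 178, Princeton, 2012.

\bibitem{Go1} A.R.~Gover, Invariants and calculus for projective geometries, \emph{Math. Ann.} 306 (1996).

\bibitem{Go2} A.R.~Gover, Invariant theory and calculus for conformal geometries, \emph{Adv. Math.} 163 (2001).

\bibitem{GoH} A.R.~Gover and K.~Hirachi, Conformally invariant powers of the Laplacian: a complete nonexistence theorem, \emph{J. Amer. Math. Soc.} 17 (2004).

\bibitem{Gr} C.R.~Graham, Conformally invariant powers of the Laplacian, II: nonexistence, \emph{J. London Math. Soc.} 46 (1992).

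\bibitem{GH} C.R.~Graham and K.~Hirachi, Inhomogeneous ambient metrics, arXiv:math/0611931.

\bibitem{Ha} S.~Hansoul, Existence of natural and projectively equivariant quantizations, arXiv:math/0601518.

\bibitem{HLMM} B.~Henning, X.~Lu, T.~Melia and H.~Murayama, Operator bases, $S$-matrices, and their partition functions, \emph{J. High Energy Phys.} 10 (2017), 199.

\bibitem{Hu} J.E.~Humphreys, \emph{Representations of Semisimple Lie Algebras in the BGG Category $\mathcal O$}, Amer. Math. Soc., 2008.

\bibitem{Ko} B.~Kostant, Lie algebra cohomology and the generalized Borel--Weil theorem, \emph{Ann. of Math.} 74 (1961).

\bibitem{Kr} J.~Kroeske, Invariant bilinear differential pairings on parabolic geometries, arXiv:0904.3311.

\bibitem{LO} P.~Lecomte and V.~Ovsienko, Projectively equivariant symbol calculus, \emph{Lett. Math. Phys.} 49 (1999).

\bibitem{MR} P.~Mathonet and F.~Radoux, On natural and conformally equivariant quantizations, arXiv:0707.1412.

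\bibitem{Mi} J.-P.~Michel, Conformally equivariant quantization -- a complete classification, \emph{SIGMA} 8 (2012), 022.

\bibitem{OR} V.~Ovsienko and P.~Redou, Conformally invariant differential operators on tensor densities, arXiv:math/0104232.

\bibitem{PS} C.~Peskine and L.~Szpiro, Dimension projective finie et cohomologie locale, \emph{Publ. Math. IH\'ES} 42 (1973).

\bibitem{Ra} F.~Radoux, Non-uniqueness of the natural and projectively equivariant quantization, arXiv:math/0606549.

\end{thebibliography}
\end{document}
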